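\documentclass[a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\widetilde H^s}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hd}{\mathbb H}
\newcommand{\fl}{(-\Delta)^s}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}

\title{Miranda--Talenti estimates for nonlocal equations in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dirichlet problems for symmetric stable operators of order $2s\in(0,2)$ are studied in convex domains. For second-order equations, the $L^2$ theory in such domains rests on the Miranda--Talenti inequality. A nonlocal counterpart has been missing, and for $s\ge1/2$ solutions need not even belong to $H^{2s}$.

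We prove this inequality for the fractional Laplacian, with the optimal constant one, for every order, every dimension and every bounded convex domain. It follows that all non-degenerate symmetric stable operators have the same $L^2$ domain. Moreover, Bellman and Isaacs equations with measurable coefficients have unique strong solutions under a Cordes condition, which in the plane is implied by ellipticity. A convergent finite element scheme is obtained as well.
\end{abstract}

\section{Introduction}

Symmetric stable processes of index $2s\in(0,2)$ are generated by the operators $-L_\mu$, where
\begin{equation}\label{eq:L}
L_\mu u=\int_{S^{n-1}}D_eu\,d\mu(e),\qquad
D_eu(x)=c_s\int_0^\infty\frac{2u(x)-u(x+te)-u(x-te)}{t^{1+2s}}\,dt .
\end{equation}
The constant $c_s$ is chosen such that $D_e$ has the Fourier symbol $|e\cdot\xi|^{2s}$. The spectral measure $\mu\ge0$ may be singular, and it is called elliptic if
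\begin{equation}\label{eq:ell}
\mu(S^{n-1})\le\Lambda,\qquad \int_{S^{n-1}}(e\cdot\xi)^2\,d\mu(e)\ge\lambda|\xi|^2\quad\forall\xi\in\R^n,
\end{equation}
with $\lambda,\Lambda>0$. A multiple of the surface measure gives the fractional Laplacian $\fl$.

Our subject is the exterior value problem
\begin{equation}\label{eq:bvp}
\begin{aligned}
\inf_a\sup_b\big(L_{\mu_{ab}(x)}u-f_{ab}\big)&=0&&\text{in }\Omega,\\
u&=0&&\text{in }\R^n\setminus\Omega,
\end{aligned}
\end{equation}
in a bounded convex domain $\Omega\subset\R^n$, $n\ge2$. It describes exit time games for jump processes \cite{CS,FR}. Feedback strategies are discontinuous in general, so the coefficients should be allowed to be merely measurable in $x$.

For second-order equations there is a well-known $L^2$ theory in this setting. It starts from the Miranda--Talenti inequality
\begin{equation}\label{eq:MTlocal}
\norm{\nabla^2u}_{L^2(\Omega)}\le\norm{\Delta u}_{L^2(\Omega)},
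\end{equation}
valid in convex domains for all $u\in H_0^1(\Omega)$ with $\Delta u\in L^2(\Omega)$, see \cite{Mir,Kad,Tal,Gri}. Since the constant is one, \eqref{eq:MTlocal} yields strong solutions for all measurable coefficients that satisfy the condition of Cordes \cite{Cor}. In two dimensions this covers every uniformly elliptic operator \cite{Tal}. The same argument, which Campanato \cite{Cam} formulated as nearness of operators, underlies finite element methods for linear and Bellman equations \cite{SS13,SS14,BHW}.

To our knowledge, no analogue of this theory is known for $s<1$. The first obstacle is that solutions behave like the $s$-th power of the distance to the boundary, so that they lie outside $H^{2s}(\Omega)$ when $s\ge1/2$. Already the following linear question appears to be open for such $s$. If $\Omega$ is convex, $u$ vanishes outside $\Omega$ and $\fl u\in L^2(\Omega)$, is $L_\mu u\in L^2(\Omega)$ for the other stable operators?

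We first recall the results for linear operators. Estimates in $L^p(\R^n)$ for kernels independent of $x$ are proved by Dong and Kim \cite{DK}; see \cite{Ryu} for recent work on irregular kernels. In smooth domains, Grubb \cite{Gru} identified the domain of $\fl$ with a transmission space. Abels and Grubb \cite{AG} extended this to boundaries of class $C^{1+\tau}$ with $\tau>2s$, which excludes corners and edges. In Lipschitz domains, Borthagaray and Nochetto \cite{BN} obtained regularity up to the Besov space $B^{s+1/2}_{2,\infty}$. This reaches the order $2s$ in $L^2$ only for $s<1/2$, with constants depending on the domain. Dong and Ryu \cite{DR} treat general stable operators in convex domains, but in spaces weighted by the distance to the boundary.

For nonlinear equations, the theory is mostly formulated in H\"older spaces, both in the interior \cite{CS} and at smooth boundaries \cite{RS}. Estimates in $L^p$ are among the open problems listed by Fern\'andez-Real and Ros-Oton \cite[Section~3.6]{FR}. Interior results are available for kernels of the special form introduced by Guillen and Schwab \cite{GS}, see \cite{Yu,Kit}. For general kernels without homogeneity, the integral Aleksandrov--Bakelman--Pucci estimate fails \cite{JX}. The convergence theory of numerical methods for nonlocal Bellman equations has concentrated on monotone schemes, see for instance \cite{CJ}.

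In this article we extend the Miranda--Talenti theory to all $s\in(0,1)$. We introduce a nonlocal Hessian $\HH u$, which reduces to $-\nabla^2u$ for $s=1$, and show that \eqref{eq:MTlocal} holds for $\HH$ and $\fl$ with the same constant (Theorem~\ref{thm:MT}). The proof uses neither curvature nor an approximation of the boundary. Convexity enters only because every exterior point lies on a hyperplane that misses $\Omega$. The fractional Laplacian of $u$ along this hyperplane vanishes, so the reverse inequality holds pointwise outside $\Omega$. Subtracting it from Plancherel's identity gives the estimate inside.

This inequality answers the linear question for all operators \eqref{eq:L}--\eqref{eq:ell}, with constants independent of $\Omega$ (Theorem~\ref{thm:stable}). It also gives existence, uniqueness and a global $L^2$ estimate for \eqref{eq:bvp} under a Cordes condition (Theorem~\ref{thm:isaacs}). The condition holds for all elliptic spectral measures if $n=2$. In any dimension it holds for the symbols $(A(x)\xi\cdot\xi)^s$ whenever $A$ satisfies the classical Cordes condition. Finally, we derive a convergent finite element scheme (Theorem~\ref{thm:fem}) and show that convexity cannot be dropped (Theorem~\ref{thm:annulus}).

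\section{The Miranda--Talenti inequality}

Unless stated otherwise, $s\in(0,1)$ and $\Omega\subset\R^n$, $n\ge2$, is open, bounded and convex. We write $\norm{\cdot}_D$ for the norm of $L^2(D)$, and we set
\[
\mathcal E(u,v)=\int_{\R^n}(-\Delta)^{s/2}u\,(-\Delta)^{s/2}v\,dx,\qquad [u]=\mathcal E(u,u)^{1/2}.
\]
The space $\Hs(D)$ consists of the functions in $H^s(\R^n)$ that vanish almost everywhere outside $D$. If $D$ is open and convex, then $C_c^\infty(D)$ is dense in $\Hs(D)$, as one sees by truncation, dilation and mollification.

Fourier multipliers of order $2s$ map $H^s(\R^n)$ into $H^{-s}(\R^n)$, so their values can be restricted to open sets as distributions. In this sense we define
\[
X=X(\Omega)=\{u\in\Hs(\Omega):\ \fl u\in L^2(\Omega)\},\qquad \norm u_X=\norm{\fl u}_\Omega .
\]
By the Lax--Milgram lemma, $\fl\colon X\to L^2(\Omega)$ is bijective. Its inverse is denoted by $G$. For a subspace $V\subset\R^n$ with orthogonal projection $\pi_V$, the operator $(-\Delta_V)^s$ has the symbol $|\pi_V\xi|^{2s}$.

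\subsection{A nonlocal Hessian}

The binomial series reads
\begin{equation}\label{eq:binom}
1-(1-t)^s=\sum_{j\ge1}b_jt^j\quad(|t|\le1),\qquad b_j>0,\quad b_1=s,\quad\sum_{j\ge1}b_j=1 .
\end{equation}
Let $E$ be the Hilbert sum of the Euclidean tensor spaces $(\R^n)^{\otimes2j}$, $j\ge1$. Its inner product is denoted by a dot. For unit vectors $\omega\in\R^n$ we put $\Phi(\omega)=(\sqrt{b_j}\,\omega^{\otimes2j})_{j\ge1}\in E$. Then
\begin{equation}\label{eq:kernel}
\Phi(\omega)\cdot\Phi(\nu)=1-\big(1-(\omega\cdot\nu)^2\big)^s,\qquad|\Phi(\omega)|=1 .
\end{equation}
This is the usual Hilbert space representation of a positive definite kernel on the sphere, cf.~\cite{Sch}.

\begin{definition}[Nonlocal Hessian]
The operator $\HH\colon H^s(\R^n)\to H^{-s}(\R^n;E)$ is the Fourier multiplier with symbol $|\xi|^{2s}\Phi(\xi/|\xi|)$.
\end{definition}

The first component is $\HH_1u=-\sqrt s\,\nabla^2(-\Delta)^{s-1}u$, a variant of the fractional Hessian of \cite{GS,Yu}. The remaining components vanish for $s=1$. For $s<1$ they are needed in the following identities.

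\begin{lemma}\label{lem:id}
For $u\in H^s(\R^n)$ and every unit vector $\nu$,
\begin{equation}\label{eq:hyper}
(-\Delta_{\nu^\perp})^su=\fl u-\Phi(\nu)\cdot\HH u,\qquad \tr\HH_1u=\sqrt s\,\fl u .
\end{equation}
For $u\in H^{2s}(\R^n)$ and $\kappa\ge0$,
\begin{equation}\label{eq:planch}
\norm{\kappa u+\fl u}_{\R^n}^2=\kappa^2\norm u_{\R^n}^2+2\kappa[u]^2+\norm{\HH u}_{\R^n}^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:kernel}, both sides of the first identity have the symbol $(|\xi|^2-(\xi\cdot\nu)^2)^s$. The second one follows from $b_1=s$. Identity \eqref{eq:planch} is Plancherel's theorem combined with $|\Phi|=1$.
\end{proof}

\subsection{An extended problem in the whole space}

Identity \eqref{eq:planch} cannot be applied to $u\in X$, because $\fl u$ need not be square integrable outside $\Omega$. We therefore replace the exterior condition by an equation whose solutions belong to $H^{2s}(\R^n)$.

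By convexity, $\R^n\setminus\overline\Omega$ is a union of open half-spaces, and hence of countably many of them,
\[
Q_i=\{x:\ x\cdot\nu_i>c_i\},\qquad|\nu_i|=1,\quad i=1,2,\dots
\]
The sets $P_i=Q_i\setminus\bigcup_{l<i}\overline{Q_l}$ are open, convex and disjoint, and they cover $\Omega^c=\R^n\setminus\Omega$ up to a null set. We define $\nu(x)=\nu_i$ for $x\in P_i$.

\begin{lemma}\label{lem:ext}
Let $\kappa>0$, $\theta\in(0,1)$ and $f\in L^2(\Omega)$. There is a function $u_\theta\in H^{2s}(\R^n)$ with
\begin{equation}\label{eq:ext}
\kappa u_\theta+\fl u_\theta=
\begin{cases}f&\text{in }\Omega,\\ \theta\,\Phi(\nu)\cdot\HH u_\theta&\text{in }\Omega^c,\end{cases}
\end{equation}
and it satisfies
\begin{equation}\label{eq:extest}
\kappa^2\norm{u_\theta}_{\R^n}^2+2\kappa[u_\theta]^2+\norm{\HH u_\theta}_\Omega^2\le\norm f_\Omega^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:planch}, the operator $\HH(\kappa+\fl)^{-1}$ has norm at most one from $L^2(\R^n)$ to $L^2(\R^n;E)$. Hence
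\[
g\mapsto f\,1_\Omega+\theta\,1_{\Omega^c}\,\Phi(\nu)\cdot\HH(\kappa+\fl)^{-1}g
\]
is a contraction on $L^2(\R^n)$. Its fixed point $g$ yields the solution $u_\theta=(\kappa+\fl)^{-1}g$. From \eqref{eq:planch}, \eqref{eq:ext} and $|\Phi|=1$ we get
\[
\kappa^2\norm{u_\theta}_{\R^n}^2+2\kappa[u_\theta]^2+\norm{\HH u_\theta}_{\R^n}^2
=\norm g_{\R^n}^2\le\norm f_\Omega^2+\norm{\HH u_\theta}_{\Omega^c}^2 .
\]
The last term is finite and can be subtracted from both sides.
\end{proof}

As $\theta\to1$, the exterior equation degenerates. The next lemma shows that it then enforces the Dirichlet condition.

\begin{lemma}\label{lem:vanish}
Let $\kappa>0$ and $v\in H^s(\R^n)$. Assume that $\kappa v+(-\Delta_{\nu_i^\perp})^sv=0$ in $P_i$ for all $i$, in the sense of distributions. Then $v\in\Hs(\Omega)$.
\end{lemma}
\begin{proof}
We show by induction that $v=0$ in $Q_i$. Suppose that $v=0$ in $Q_l$ for all $l<i$. Take $\chi_0\in C_c^\infty((c_i,\infty))$ and set $\chi(x)=\chi_0(x\cdot\nu_i)$. The function $\chi^2v\in H^s(\R^n)$ vanishes outside $Q_i$ and in each $Q_l$ with $l<i$. It therefore belongs to $\Hs(P_i)$, and by density it is an admissible test function. Multiplication by $\chi$ commutes with $(-\Delta_{\nu_i^\perp})^{s/2}$, so that
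\[
\kappa\norm{\chi v}_{\R^n}^2+\norm{(-\Delta_{\nu_i^\perp})^{s/2}(\chi v)}_{\R^n}^2=0 .
\]
Since $\chi_0$ is arbitrary, $v=0$ in $Q_i$.
\end{proof}

\begin{theorem}[Nonlocal Miranda--Talenti inequality]\label{thm:MT}
For every $u\in X$ we have $\HH u\in L^2(\Omega;E)$ and
\begin{equation}\label{eq:MT}
\norm{\HH u}_\Omega\le\norm{\fl u}_\Omega .
\end{equation}
In no domain can the constant one be lowered.
\end{theorem}
\begin{proof}
Fix $\kappa>0$ and apply Lemma~\ref{lem:ext} with $f=\kappa u+\fl u$ in $\Omega$. By \eqref{eq:extest} there is a sequence $\theta\to1$ along which $u_\theta$ converges weakly in $H^s(\R^n)$ to some $v$, and $\HH u_\theta$ converges weakly in $L^2(\Omega;E)$. The latter limit is the restriction of $\HH v$, whence $\norm{\HH v}_\Omega\le\norm f_\Omega$.

In $\Omega$ and in each $P_i$, equation \eqref{eq:ext} has constant coefficients, and we can pass to the limit in the sense of distributions. With \eqref{eq:hyper} this gives
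\[
\kappa v+\fl v=f\quad\text{in }\Omega,\qquad\kappa v+(-\Delta_{\nu_i^\perp})^sv=0\quad\text{in }P_i .
\]
Lemma~\ref{lem:vanish} implies $v\in\Hs(\Omega)$. Thus $u$ and $v$ solve the same coercive Dirichlet problem, and $u=v$. We have shown that $\norm{\HH u}_\Omega\le\norm{\kappa u+\fl u}_\Omega$, and \eqref{eq:MT} follows as $\kappa\to0$.

For the last assertion, take $x_0\in\Omega$, $0\ne\varphi\in C_c^\infty(\R^n)$ and $u=\varphi((\cdot-x_0)/r)$. As $r\to0$, the quotient of the two sides of \eqref{eq:MT} tends to $\norm{\HH\varphi}_{\R^n}/\norm{\fl\varphi}_{\R^n}=1$.
\end{proof}

\begin{remark}
The proof applies verbatim to $s=1$, where it gives \eqref{eq:MTlocal} in an arbitrary bounded convex domain.
\end{remark}

\section{The continuous problem}

\subsection{Operators with constant coefficients}

We will apply Theorem~\ref{thm:MT} on sections of $\Omega$. Let $V\subset\R^n$ be a subspace and $u\in\Hs(\Omega)$. For $z\in V^\perp$ put $u_z(y)=u(y+z)$ and $\Omega_z=\{y\in V:\ y+z\in\Omega\}$. The sets $\Omega_z$ are convex, and $u_z\in\Hs(\Omega_z)$ for almost all $z$.

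A multiplier $T$ of order $2s$ whose symbol depends only on $\pi_V\xi$ acts on each section separately. By Fubini's theorem and testing with a countable family of tensor products, $Tu\in L^2(\Omega)$ holds if and only if $\int\norm{Tu_z}_{\Omega_z}^2\,dz<\infty$. In this case $(Tu)_z=Tu_z$ in $\Omega_z$ for almost all $z$.

\begin{lemma}\label{lem:sub}
For $u\in X$ and every subspace $V\ne\{0\}$,
\[
\norm{(-\Delta_V)^su}_\Omega\le2^{\,n-\dim V}\norm{\fl u}_\Omega .
\]
\end{lemma}
\begin{proof}
For a hyperplane this follows from \eqref{eq:hyper} and \eqref{eq:MT}. Suppose that the claim holds for a subspace $W$ with $\dim W\ge2$, and let $V$ be a hyperplane in $W$. Almost every section of $u$ parallel to $W$ lies in $X(\Omega_z)$. We apply the hyperplane case on these sections and integrate over $z$, which gives $\norm{(-\Delta_V)^su}_\Omega\le2\norm{(-\Delta_W)^su}_\Omega$. Induction on the codimension concludes the proof.
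\end{proof}

In particular, the quantity
\[
M(u)=\sup_{|e|=1}\norm{D_eu}_\Omega
\]
is finite for $u\in X$. Conversely, $\fl$ is a multiple of the mean of the operators $D_e$, so that $\norm{\fl u}_\Omega\le C(n,s)M(u)$ for $u\in\Hs(\Omega)$. For arbitrary $v\in\R^n$ we denote by $D_v$ the multiplier with symbol $|v\cdot\xi|^{2s}$. The first of the following inequalities is a nonlocal version of the acute angle inequality of Sobolevskii and Ladyzhenskaya, cf.~\cite{LU}.

\begin{lemma}\label{lem:pairs}
Let $u\in X$, let $e,e'$ be unit vectors and let $v,v'\in\R^n$. Then
\begin{align}
\int_\Omega D_eu\,D_{e'}u\,dx&\ge0,\label{eq:acute}\\
\norm{D_eu-D_{e'}u}_\Omega&\le6\,|e-e'|^sM(u),\label{eq:cont}\\
\norm{D_{v+v'}u}_\Omega&\le8\,\big(\norm{D_vu}_\Omega+\norm{D_{v'}u}_\Omega\big).\label{eq:subadd}
\end{align}
\end{lemma}
\begin{proof}
Let $V$ be a two-dimensional subspace containing $e$ and $e'$. By Lemma~\ref{lem:sub}, almost every section of $u$ parallel to $V$ lies in $X(\Omega_z)$. Put $g=(-\Delta_V)^su$ and let $P$ be the two-dimensional nonlocal Hessian of the sections. Theorem~\ref{thm:MT} gives $\norm P_\Omega\le\norm g_\Omega$. With $\perp$ denoting the rotation by a right angle in $V$, we obtain from \eqref{eq:hyper} and \eqref{eq:kernel}
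\[
D_eu=g-a\cdot P,\qquad D_{e'}u=g-a'\cdot P,\qquad a\cdot a'=1-|e\cdot e'^\perp|^{2s}\ge0,
\]
where $a=\Phi(e^\perp)$ and $a'=\Phi(e'^\perp)$.

The vectors $m=(a+a')/2\ne0$ and $d=(a-a')/2$ are orthogonal, and $|m|^2+|d|^2=1$. With $p=m\cdot P/|m|$ we have $(d\cdot P)^2\le|d|^2(|P|^2-p^2)$. Consequently,
\[
D_eu\,D_{e'}u=(g-|m|p)^2-(d\cdot P)^2\ge|d|^2\big(g^2-|P|^2\big)+(|m|g-p)^2 .
\]
Integration over $\Omega$ proves \eqref{eq:acute}.

For an orthonormal basis $e_1,e_2$ of $V$ the corresponding vector $m$ has length $2^{-1/2}$. Hence $\frac12\norm{D_{e_1}u+D_{e_2}u}_\Omega\ge(1-2^{-1/2})\norm g_\Omega$, and
\begin{equation}\label{eq:gbound}
\norm g_\Omega\le2\big(\norm{D_{e_1}u}_\Omega+\norm{D_{e_2}u}_\Omega\big)\le4M(u).
\end{equation}
Together with $|a-a'|\le\sqrt2\,|e-e'|^s$ this gives \eqref{eq:cont}.

Next, $\norm{D_{e_1+e_2}u}_\Omega\le2^s\cdot2\norm g_\Omega$, so \eqref{eq:gbound} yields \eqref{eq:subadd} for orthonormal $v,v'$. If $v,v'$ are linearly independent, choose an invertible matrix $T$ with $Te_1=v$ and $Te_2=v'$. The domain $T^{-1}\Omega$ is convex, and $D_w(u\circ T)=(D_{Tw}u)\circ T$ for all $w$. In particular $M(u\circ T)<\infty$, so $u\circ T\in X(T^{-1}\Omega)$, and the orthonormal case applies. For parallel vectors, \eqref{eq:subadd} follows from $D_{tv}=|t|^{2s}D_v$.
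\end{proof}

The symbol of $L_\mu$ lies between $\lambda|\xi|^{2s}$ and $\Lambda|\xi|^{2s}$ if \eqref{eq:ell} holds. The equation $L_\mu u=f$ in $\Omega$ therefore has a unique weak solution $u\in\Hs(\Omega)$ for each $f\in L^2(\Omega)$.

\begin{theorem}[Global regularity]\label{thm:stable}
Let $\mu$ satisfy \eqref{eq:ell} and let $f\in L^2(\Omega)$. The weak solution of $L_\mu u=f$ belongs to $X$, and
\[
\norm{\HH u}_\Omega+\sup_{|e|=1}\norm{D_eu}_\Omega\le C\,\norm f_\Omega
\]
with $C=C(n,s,\lambda,\Lambda)$ independent of $\Omega$. In particular, $X=\{u\in\Hs(\Omega):\ L_\mu u\in L^2(\Omega)\}$ for every elliptic $\mu$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:sub}, $L_\mu\colon X\to L^2(\Omega)$ is bounded. We first prove the a~priori estimate
\begin{equation}\label{eq:apriori}
M(u)\le C\norm{L_\mu u}_\Omega\quad\forall u\in X .
\end{equation}
Partition the sphere into $N=N(n,r)$ Borel sets of diameter at most $r$, with $r$ to be fixed below. Let $Z$ be the union of those sets whose measure is at least $\lambda/(2N)$. For every unit vector $\xi$ we have $\int_Z(e\cdot\xi)^2d\mu\ge\lambda/2$. Hence some $e\in Z$ satisfies $(e\cdot\xi)^2\ge\lambda/(2\Lambda)$.

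Taking $\xi$ orthogonal to the vectors already chosen, we find successively $e_1,\dots,e_n\in Z$ with $|\det(e_1,\dots,e_n)|\ge(\lambda/(2\Lambda))^{n/2}$. By Cramer's rule, every unit vector is a combination of these vectors with coefficients of modulus at most $(2\Lambda/\lambda)^{n/2}$. Repeated use of \eqref{eq:subadd} gives
\[
M(u)\le C_1\max_k\norm{D_{e_k}u}_\Omega,
\]
where $C_1$ depends on $n$ and $\Lambda/\lambda$, but not on $r$.

Let the maximum be attained at $e_k$, and let $U$ be the set of the partition containing $e_k$. We fix $r$ such that $6r^sC_1\le1/2$. By \eqref{eq:cont},
\[
\int_\Omega D_{e_k}u\,D_eu\,dx\ge\tfrac12\norm{D_{e_k}u}_\Omega^2\quad\forall e\in U .
\]
For all other directions the integral is non-negative by \eqref{eq:acute}. Integration with respect to $\mu$ leads to
\[
\int_\Omega D_{e_k}u\,L_\mu u\,dx\ge\frac\lambda{4N}\norm{D_{e_k}u}_\Omega^2,
\]
and \eqref{eq:apriori} follows from the Cauchy--Schwarz inequality.

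The convex combinations of $\mu$ and the spectral measure of $\fl$ satisfy \eqref{eq:ell} with common constants. Thus \eqref{eq:apriori} holds uniformly along this segment. Since $\norm u_X\le C\,M(u)$ and $\fl\colon X\to L^2(\Omega)$ is bijective, the method of continuity shows that $L_\mu\colon X\to L^2(\Omega)$ is bijective. By uniqueness, the solution in $X$ is the weak solution. The bound for $\HH u$ follows from \eqref{eq:MT}.
\end{proof}

\subsection{Operators with measurable coefficients}

\begin{definition}[Cordes condition]
A stable operator with symbol $m$ satisfies the Cordes condition with constant $\varepsilon\in(0,1]$ if there are $\gamma>0$ and $B\in E$ such that
\begin{equation}\label{eq:cordes}
\gamma\,m(\omega)=1-B\cdot\Phi(\omega)\quad\forall\omega\in S^{n-1},\qquad|B|^2\le1-\varepsilon .
\end{equation}
\end{definition}

For $s=1$ and $m(\xi)=A\xi\cdot\xi$ this is the classical requirement $|I-\gamma A|^2\le1-\varepsilon$, with the Frobenius norm.

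\begin{lemma}\label{lem:examples}
The Cordes condition holds in the following cases.
\begin{enumerate}
\item[a)] The dimension is $n=2$ and $\mu$ satisfies \eqref{eq:ell}. The constant is $\lambda/\Lambda$.
\item[b)] The symbol is $(A\xi\cdot\xi)^s$, where $A$ is symmetric and positive definite with $|A|^2/(\tr A)^2\le1/(n-1+\varepsilon)$. The constant is $\varepsilon^s$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case a) take $\gamma=1/\mu(S^1)$ and $B=\gamma\int\Phi(e^\perp)\,d\mu(e)$. The identity in \eqref{eq:cordes} follows from \eqref{eq:kernel}, and
\[
1-|B|^2=\gamma^2\iint|e\cdot e'^\perp|^{2s}\,d\mu\,d\mu\ge\gamma^2\iint(e\cdot e'^\perp)^2\,d\mu\,d\mu\ge\frac\lambda\Lambda .
\]
In case b) put $\gamma_0=\tr A/|A|^2$ and $K=I-\gamma_0A$. Then $|K|^2=n-(\tr A)^2/|A|^2\le1-\varepsilon$. By \eqref{eq:binom},
\[
\gamma_0^s(A\omega\cdot\omega)^s=(1-K\omega\cdot\omega)^s=1-B\cdot\Phi(\omega)
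\quad\text{with}\quad B=\big(\sqrt{b_j}\,K^{\otimes j}\big)_{j\ge1}.
\]
Finally, $|B|^2=\sum_jb_j|K|^{2j}=1-(1-|K|^2)^s\le1-\varepsilon^s$.
\end{proof}

We make the following assumptions on \eqref{eq:bvp}. The index sets are countable, and $\sup_{a,b}|f_{ab}|\in L^2(\Omega)$. The operators $L_{\mu_{ab}(x)}$ satisfy \eqref{eq:cordes} with a common constant $\varepsilon$ and with measurable $\gamma_{ab}(x)$ and $B_{ab}(x)$, where $\gamma_{ab}$ lies between two positive constants. By Lemma~\ref{lem:examples}, this admits all measurable and uniformly elliptic spectral measures in the plane. It also admits all bounded, measurable and uniformly positive definite Cordes matrices $A_{ab}(x)$ in any dimension.

For $u\in X$, the operators in \eqref{eq:bvp} are defined almost everywhere in $\Omega$ by
\begin{equation}\label{eq:defL}
\gamma_{ab}(x)\,L_{\mu_{ab}(x)}u(x)=\fl u(x)-B_{ab}(x)\cdot\HH u(x).
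\end{equation}
This definition is consistent with \eqref{eq:L} and independent of the choice of $\gamma_{ab}$ and $B_{ab}$. Indeed, for the mollifications of $u$, formula \eqref{eq:defL} agrees with \eqref{eq:L} at every point, by Fourier inversion. By Theorem~\ref{thm:MT}, the right-hand sides converge in $L^2_{\mathrm{loc}}(\Omega)$ as the mollification is removed, uniformly in $a$ and $b$. A \emph{strong solution} is a function $u\in X$ that satisfies \eqref{eq:bvp} almost everywhere.

\begin{theorem}[Strong solutions]\label{thm:isaacs}
Under the above assumptions, problem \eqref{eq:bvp} has exactly one strong solution. With $q=\sqrt{1-\varepsilon}$, it satisfies
\[
\norm{\HH u}_\Omega\le\norm{\fl u}_\Omega\le\frac1{1-q}\,\Big\lVert\sup_{a,b}\gamma_{ab}|f_{ab}|\Big\rVert_\Omega .
\]
\end{theorem}
\begin{proof}
We renormalize the equation as in \cite{SS14}. The factors $\gamma_{ab}$ lie between two positive constants, so multiplying by them inside the infimum and supremum does not change the sign of the left-hand side of \eqref{eq:bvp}. By \eqref{eq:defL}, the equation is thus equivalent to
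\begin{equation}\label{eq:renorm}
\fl u+\mathcal N(\HH u)=0,\qquad
\mathcal N(P)=\inf_a\sup_b\big(-B_{ab}\cdot P-\gamma_{ab}f_{ab}\big).
\end{equation}
We have $|\mathcal N(P)-\mathcal N(P')|\le q|P-P'|$ pointwise. By \eqref{eq:MT}, the map $g\mapsto-\mathcal N(\HH Gg)$ is a contraction on $L^2(\Omega)$ with constant $q<1$. Strong solutions correspond to its fixed points via $u=Gg$. The fixed point satisfies $\norm g_\Omega\le\norm{\mathcal N(0)}_\Omega+q\norm g_\Omega$, which gives the estimate.
\end{proof}

\section{Discretization}

In this section $\Omega$ is a convex polytope. We combine Theorem~\ref{thm:MT} with the finite element Hessian of Lakkis and Pryer \cite{LP}. For second-order equations, such a Hessian is tested with its trace and controlled by a discrete Miranda--Talenti estimate in \cite{BHW}. Here we use two meshes instead of jump penalties.

Let $V_h$ and $W_H$ be Lagrange finite element spaces in $H_0^1(\Omega)$ of fixed degree, on quasi-uniform meshes of sizes $h$ and $H\le1$. Interpolation of the standard inverse inequality gives $[w]\le C_{\mathrm{inv}}H^{-s}\norm w_\Omega$ for $w\in W_H$. The same bound holds in the space $W_H(E)$ of finite element functions with coefficients in $E$. The $L^2$ projections onto $W_H$ and $W_H(E)$ are both denoted by $\Pi$.

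The Galerkin solution operator $G_h\colon L^2(\Omega)\to V_h$ is defined by $\mathcal E(G_hg,v)=\int_\Omega gv\,dx$ for all $v\in V_h$. We set
\[
\delta_h=\sup_{\norm g_\Omega=1}[Gg-G_hg],\qquad\rho=C_{\mathrm{inv}}H^{-s}\delta_h .
\]
Since $G\colon L^2(\Omega)\to\Hs(\Omega)$ is compact, $\delta_h\to0$ as $h\to0$. Thus $\rho$ is small if $h$ is small enough compared with $H$.

\begin{definition}[Discrete nonlocal Hessian]
For $v\in\Hs(\Omega)$, the function $\Hd v\in W_H(E)$ is defined by
\[
\int_\Omega\Hd v\cdot w\,dx=\langle\HH v,w\rangle\quad\forall w\in W_H(E).
\]
\end{definition}

\begin{lemma}[Discrete Miranda--Talenti inequality]\label{lem:discrete}
For $v\in\Hs(\Omega)$ and $g\in L^2(\Omega)$,
\[
\norm{\Hd v}_\Omega\le C_{\mathrm{inv}}H^{-s}[v],\qquad\norm{\Hd G_hg}_\Omega\le(1+\rho)\norm g_\Omega .
\]
Moreover, $\Hd v=\Pi\HH v$ for $v\in X$.
\end{lemma}
\begin{proof}
Plancherel's theorem gives $|\langle\HH v,w\rangle|\le[v][w]$, and the first estimate follows with $w=\Hd v$. For $v\in X$, the identity $\langle\HH v,w\rangle=\int_\Omega\HH v\cdot w\,dx$ extends from $C_c^\infty(\Omega;E)$ to $W_H(E)$ by density. Hence $\Hd v=\Pi\HH v$. Now write $\Hd G_hg=\Pi\HH Gg+\Hd(G_hg-Gg)$, and apply \eqref{eq:MT} and the first estimate.
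\end{proof}

The discrete version of \eqref{eq:renorm} is to find $(u_h,g_H)\in V_h\times W_H$ such that
\begin{equation}\label{eq:scheme}
\begin{aligned}
\mathcal E(u_h,v)&=\int_\Omega g_Hv\,dx&&\forall v\in V_h,\\
\int_\Omega\big(g_H+\mathcal N(\Hd u_h)\big)w\,dx&=0&&\forall w\in W_H .
\end{aligned}
\end{equation}
The infinite vector $\Hd u_h$ need not be formed. For a fixed operator $L_\mu$ satisfying \eqref{eq:cordes}, the function $B\cdot\Hd u_h$ is obtained from the stiffness matrices of $\fl$ and $L_\mu$ and the mass matrix of $W_H$.

\begin{theorem}[Convergence]\label{thm:fem}
Let the assumptions of Theorem~\ref{thm:isaacs} hold, and let $q(1+\rho)\le\bar q<1$. Then \eqref{eq:scheme} has a unique solution, and
\[
[u-u_h]+\norm{\HH u-\Hd u_h}_\Omega\le C(1+\rho)\Big(\norm{\HH u-\Pi\HH u}_\Omega+H^{-s}\inf_{v\in V_h}[u-v]\Big),
\]
where $C$ depends only on $n$, $s$, $\bar q$, $C_{\mathrm{inv}}$ and $\operatorname{diam}\Omega$. The right-hand side tends to zero as $H\to0$ and $\rho\to0$.
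\end{theorem}
\begin{proof}
The scheme is equivalent to $u_h=G_hg_H$ and $g_H=-\Pi\mathcal N(\Hd G_hg_H)$. By Lemma~\ref{lem:discrete}, this is a fixed point equation for a contraction with constant $\bar q$.

Let $g=\fl u$, $\eta_1=\norm{\HH u-\Pi\HH u}_\Omega$ and $\eta_2=[u-G_hg]=\inf_{v\in V_h}[u-v]$. The trace identity in \eqref{eq:hyper} gives $\norm{g-\Pi g}_\Omega\le\sqrt{n/s}\,\eta_1$. Subtracting the scheme from the projection of \eqref{eq:renorm}, we obtain
\[
\norm{g-g_H}_\Omega\le\sqrt{n/s}\,\eta_1+q\norm{\HH u-\Hd u_h}_\Omega .
\]
On the other hand, $\HH u-\Hd u_h=(\HH u-\Hd u)+\Hd(u-G_hg)+\Hd G_h(g-g_H)$, so that
\[
\norm{\HH u-\Hd u_h}_\Omega\le\eta_1+C_{\mathrm{inv}}H^{-s}\eta_2+(1+\rho)\norm{g-g_H}_\Omega .
\]
As $q(1+\rho)\le\bar q<1$, these two inequalities bound both left-hand sides. The Poincar\'e inequality in $\Hs(\Omega)$ gives $[u-u_h]\le\eta_2+C\norm{g-g_H}_\Omega$, which completes the estimate.

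Finally, $\eta_1\to0$ as $H\to0$ because $\HH u\in L^2(\Omega;E)$, and $C_{\mathrm{inv}}H^{-s}\eta_2\le\rho\norm g_\Omega$.
\end{proof}

\section{A problem in a non-convex domain}

Without convexity, \eqref{eq:MT} fails for $s>1/2$ even if the constant one is replaced by any other constant independent of the domain. We write $B_r$ for the disc of radius $r$ centered at the origin.

\begin{theorem}\label{thm:annulus}
Let $n=2$, $s>1/2$ and $\Omega_r=B_1\setminus\overline{B_r}$. Let $u_r\in\Hs(\Omega_r)$ solve $\fl u_r=1$ in $\Omega_r$. Then
\[
\norm{\HH_1u_r}_{\Omega_r}\ge c\,r^{1-2s}
\]
for some $c>0$ and all sufficiently small $r$.
\end{theorem}
\begin{proof}
The solution in $B_1$ is $u_0=c_0(1-|x|^2)_+^s$ with $c_0>0$. The functions $u_r$ are continuous on $\R^2$ and smooth in $\Omega_r$, see \cite[Chapter~2]{FR}. Let $\Psi=(-\Delta)^{-s}\sigma$ be the Riesz equilibrium potential of $\overline{B_1}$, see \cite{Lan}. Here $\sigma\ne0$ is a finite, radial, non-negative measure on $\overline{B_1}$. The function $\Psi$ is continuous, equals one on $\overline{B_1}$ and tends to zero at infinity.

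The function $u_0-u_r-c_0\Psi(\cdot/r)$ is $s$-harmonic in $\Omega_r$, and its supremum norm outside $\Omega_r$ tends to zero as $r\to0$. By the maximum principle it tends to zero uniformly in $\R^2$. Therefore $U_r=u_r(r\,\cdot)$ converges pointwise and boundedly to $c_0(1-\Psi)$.

For a test function $\varphi$, the function $\HH_1\varphi$ is $O((1+|x|)^{-2-2s})$ and has mean zero. Dominated convergence shows that, in the sense of distributions on $\{|x|>1\}$,
\[
\HH_1U_r\to-c_0\HH_1\Psi=c_0\sqrt s\,\nabla^2(-\Delta)^{-1}\sigma=-\frac{c_0\sqrt s\,\sigma(\R^2)}{2\pi}\,\nabla^2\log|x| .
\]
The last equality is Newton's theorem for the radial measure $\sigma$. The limit does not vanish on $B_2\setminus\overline{B_1}$, so the $L^2$ norms of $\HH_1U_r$ on this annulus stay away from zero. By scaling, these norms are at most $r^{2s-1}\norm{\HH_1u_r}_{\Omega_r}$.
\end{proof}

\section{Conclusion and outlook}

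The Miranda--Talenti inequality holds for the fractional Laplacian of every order, with the same constant as in the classical case. As a result, the $L^2$ theory for second-order equations with measurable coefficients in convex domains carries over to symmetric stable operators. In the plane no assumption beyond ellipticity is needed.

Several questions remain. We have treated only the exponent $p=2$, so the general $L^p$ problem of \cite[Section~3.6]{FR} is not settled here. The proofs use the symmetry and the homogeneity of the kernels, and for measurable coefficients in dimension $n\ge3$ they require the Cordes condition. We have not compared strong solutions with viscosity solutions. It would also be useful to know whether a suitable stabilization of \eqref{eq:scheme} permits a single mesh for both unknowns.

\end{document}
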